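# From Low-Degree Bounds to Threshold Tests in Sparse Models

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the Kesten–Stigum bound is the exact detection threshold for polynomial threshold functions in the sparse stochastic block model. Below this bound, strong detection cannot be achieved by thresholding a polynomial of degree $n^c$, whatever its coefficients. The best tradeoff between type I and II errors for such tests is that of short cycle counts, and rounding such polynomials does not achieve weak recovery.

These results follow from a theorem that holds under every finite product null distribution, however biased. The low-degree likelihood ratio determines the power of every polynomial threshold test, at the cost of a polynomial increase in degree and a polylogarithmic factor. In this sense we answer a question of Kunisky, Wein and Bandeira (2019) for all such nulls. The planted distribution needs no symmetry and no added noise.

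## 1 Introduction

Let $\mathbb P$ ("planted") and $\mathbb Q$ ("null") be known distributions, and suppose we see one sample from one of them. A natural test is to evaluate a polynomial $f$ of degree $D$ and report $h=\mathbf 1\{f>0\}$. Such an $h$ is a *polynomial threshold function (PTF)* of degree $D$. A sequence of tests achieves *strong detection* if $\mathbb Q(h=1)\to0$ and $\mathbb P(h=1)\to1$.

The usual evidence that a testing problem is hard is a bound on the *low-degree likelihood ratio (LDLR)* [HS17, KWB19, Wei25]. This compares the planted mean of $f$ with its second moment under the null. Both can be dominated by rare events, so the bound says nothing immediate about the sign of $f$. Kunisky, Wein and Bandeira asked whether a bounded LDLR nevertheless rules out PTF tests [KWB19, Question 4.2]. The lack of general tools for this question is noted again in [BW26].

We first describe our results for the stochastic block model, and then the general theorem behind them.

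### 1.1 The block model and short cycles

**Definition 1.1 (Sparse stochastic block model).** Fix $d>0$, a distribution $\pi$ on $[K]$ with full support, and a symmetric matrix $A\in[-1,\infty)^{K\times K}$ with $\sum_b\pi_bA(a,b)=0$ for all $a$. We observe a graph on $[n]$.

- Under $\mathbb Q$, it is the Erdős–Rényi graph $G(n,d/n)$.
- Under $\mathbb P$, labels $\sigma_1,\dots,\sigma_n$ are drawn i.i.d. from $\pi$. Each edge $ij$ then appears independently with probability $\frac dn(1+A(\sigma_i,\sigma_j))$.

Let $\lambda_1,\dots,\lambda_K\in[-1,1]$ be the eigenvalues of the matrix $(A(a,b)\pi_b)_{a,b}$, and put $\lambda=\max_i|\lambda_i|$.

Below the *Kesten–Stigum (KS) bound*, that is, when $d\lambda^2<1$, strong detection and weak recovery are conjectured to be computationally hard [DKMZ11]. Exhaustive search succeeds in part of this regime [BMNN16, AS18]. Low-degree lower bounds in the sense of moments are known for detection [HS17, BBK+21] and for recovery [SW25].

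Some information is always visible in short cycles. For $j\ge3$, let $Z_j$ count the $j$-cycles, and set
$$\mu_j=\frac{d^j}{2j},\qquad \delta_j=\sum_i\lambda_i^j .$$
We use the following standard consequence of the method of factorial moments [MNS15, BMNN16].

**Fact 1.2.** For fixed $J$, the counts $Z_3,\dots,Z_J$ converge in distribution, and in all joint moments, to independent Poisson variables. Their means are $\mu_j$ under $\mathbb Q$ and $\mu_j(1+\delta_j)$ under $\mathbb P$.

Write $\mathbb Q_\infty$ and $\mathbb P_\infty$ for the limiting product laws of $(Z_j)_{j\ge3}$. When $d\lambda^2<1$, the density $W=d\mathbb P_\infty/d\mathbb Q_\infty$ exists and $\mathbb E_{\mathbb Q_\infty} W^2=\exp(\sum_j\mu_j\delta_j^2)<\infty$. By the Neyman–Pearson lemma, the best power of a level-$\alpha$ test in this limiting problem is
$$\beta(\alpha)=\inf_{\tau\ge0}\big\{\tau\alpha+\mathbb E_{\mathbb Q_\infty}(W-\tau)_+\big\}.$$
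The function $\beta$ is continuous on $[0,1]$, and $\beta(0)=0$.

**Theorem 1.3 (Main result for the block model).** There is an absolute constant $c>0$ such that the following hold whenever $d\lambda^2<1$.

(a) Every sequence of PTFs $h$ of degree at most $n^c$ in the edge indicators satisfies
$$\mathbb P(h=1)\le\beta\big(\mathbb Q(h=1)\big)+o(1).$$
In particular, no such sequence achieves strong detection.

(b) Suppose each estimated label $\hat\sigma_i\in[K]$ is a function of $O(1)$ PTFs of degree at most $n^c$. Then for all $a,b\in[K]$,
$$\frac1n\#\{i:\hat\sigma_i=a,\ \sigma_i=b\}-\frac{\pi_b}{n}\#\{i:\hat\sigma_i=a\}\to0\quad\text{in probability under }\mathbb P.$$

The two parts can be read as follows.

- **Detection.** Part (a) is sharp. PTFs of constant degree, with a randomized threshold, come arbitrarily close to every point of the curve $\beta$. When $d\lambda^2\ge1$, PTFs of arbitrarily slowly growing degree achieve strong detection (Remark 5.2).
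- **Recovery.** Part (b) says that the estimated partition is asymptotically independent of the true one. It covers, for example, $\hat\sigma_i=\arg\max_a f_{i,a}$ for arbitrary polynomials $f_{i,a}$ of degree $n^c$.

### 1.2 A general transfer theorem

Let $\Omega=\Omega_1\times\dots\times\Omega_N$ with $|\Omega_i|\le q$ and $N,q\ge2$. Let $\mathbb Q$ be a product measure on $\Omega$ with full support. A function has *degree at most $D$* if it is a sum of functions that each depend on at most $D$ coordinates. On bits this is the usual degree. The LDLR $L_{\le k}$ is the orthogonal projection of $d\mathbb P/d\mathbb Q$ onto degree at most $k$ in $L^2(\mathbb Q)$.

**Theorem 1.4 (Transfer theorem).** There is an absolute constant $C_0$ with the following property. Let $h$ be a PTF of degree $D\ge1$ on $\Omega$, let $\varepsilon\in(0,1)$, and let
$$k\ge\big(2D\log(Nq)/\varepsilon\big)^{C_0}.$$
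Then there are polynomials $p_0,p_1$ of degree at most $k$ with
$$|h-p_0|\le p_1\ \text{ everywhere on }\Omega,\qquad \|p_1\|_{L^2(\mathbb Q)}\le\varepsilon. \tag{1}$$
Consequently, every distribution $\mathbb P$ on $\Omega$ satisfies
$$\big|\,\mathbb P(h=1)-\mathbb E_{\mathbb Q}[L_{\le k}\,h]\,\big|\le2\varepsilon\|L_{\le k}\|_{L^2(\mathbb Q)}. \tag{2}$$

Thus a PTF behaves as though the likelihood ratio were $L_{\le k}$. By Cauchy–Schwarz, (2) gives
$$\mathbb P(h=1)\le\|L_{\le k}\|_{L^2(\mathbb Q)}\Big(\sqrt{\mathbb Q(h=1)}+2\varepsilon\Big),$$
so a bounded LDLR rules out strong detection by PTFs. The degree $k$ depends neither on the coefficients of the PTF nor on the smallest atom of $\mathbb Q$. Section 5.3 gives a second application, to planted constraint satisfaction.

**Remark 1.5 (A polynomial loss in degree is necessary).** Let $\mathbb Q$ be uniform on $m$ blocks of $m$ bits, and obtain $\mathbb P$ by conditioning every block to have even weight. Then $L_{\le m-1}=1$. Let $g$ be the monic polynomial whose roots are the even integers within $\sqrt{m\log m}$ of $m/2$. The test $\sum_{\text{blocks}}g(\text{weight})^2<1$ has degree $O(\sqrt{m\log m})$ and achieves strong detection.

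### 1.3 Proof overview

Let $h=\mathbf 1\{f>0\}$. The difficulty is that the values of $f$ can span a doubly exponential range. An approximation error that is exponentially small under $\mathbb Q$ can therefore become enormous when multiplied by $f$. Our proof never performs this multiplication.

**Step 1: from restrictions to boxes.** Take $X\sim\mathbb Q$ and give a few random coordinates additional, independently drawn values. The resulting product set is a *box* around $X$. We show that $f$ is usually of controlled size on such a box, and nearly constant in $L^4$ when each coordinate has at most two values. This reduces to a statement about uniform bits, so the bias of $\mathbb Q$ disappears.

**Step 2: from boxes to certificates.** We overwrite almost all coordinates along a random walk that avoids large values of $f$. Telescoping along the walk writes $f$ as a function of few coordinates plus discrete derivatives, and we recurse on the derivatives. The walk is reversible, so the derivatives are evaluated at typical points. We obtain a fixed tree of exact decompositions of $f$. On most boxes, one of them has only small terms.

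**Step 3: from certificates to polynomials.** Averaging over boxes through $x$ acts as noise and suppresses high degrees. The averaged terms therefore have very accurate low-degree approximations. The decompositions give identities of degree at most two among these averages. Wherever the approximations nearly satisfy the identities, a ratio of two of them recovers $f(x)$, even if $x$ is atypical. Summing over the possible values of $f$ gives (1).

### 1.4 Relation to prior work

**Comparison to Diakonikolas–Kane [DK26].** They prove that matching $\tilde O(D^2/\varepsilon^2)$ Gaussian moments fools degree-$D$ PTFs, improving on [Kan11]. Their bound is dimension-free and nearly optimal, and ours is neither. Both proofs split according to the size of $f$ and use squares of smoothed indicators. Theirs relies on the Gaussian wave operator and Gaussian anticoncentration. Anticoncentration fails badly for sparse bits, where an arbitrarily large coefficient can multiply a rare subgraph. Steps 2 and 3 handle this.

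**Other lower bounds for PTFs.** PTF lower bounds have been proved for non-Gaussian component analysis [DKLP25] and for noisy lifts of regular graphs [Yu26]. Hsieh et al. [HKK+26] draw consequences from a vanishing LDLR for symmetric statistics and Gaussian subgraph counts, after noise is added. See [BW26] for further references. Bounded independence fools halfspaces [DGJ+10] and quadratic PTFs [DKN10] on uniform bits. None of these results covers the sparse block model, whose null is heavily biased and whose LDLR does not tend to $1$.

**Techniques we borrow.** Using algebraic identities to certify $L^2$ approximations goes back to work on DNFs and $\mathsf{AC}^0$ [Baz09, Raz09, Bra10]. Lemma 3.1 is a Boolean analogue of Gaussian local hyperconcentration [OST20], and is related to the restriction lemma of [KKL17]. The weighted degree operators in its proof are modeled on the proof of the Gotsman–Linial bound in [OAI26], although we prove everything we need about them. Appendix B ends with a tail-space argument of Mendel and Naor [MN14].

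### 1.5 Discussion and future directions

We have not optimized $C_0$ or $c$. In the block model one expects Theorem 1.3 to hold for much larger degrees. Because of the factor $\log(Nq)$, Theorem 1.4 gives nothing for planted clique, where the LDLR is bounded only up to degree about $\log^2n$. It would be interesting to remove this factor, and to treat nulls that are not products.

### 1.6 Organization

Section 2 fixes notation. Section 3 carries out the three steps, and Section 4 combines them to prove Theorem 1.4. Section 5 contains the applications. Two analytic lemmas are proved in Appendices A and B.

## 2 Notation and Background

### 2.1 Conventions

Logarithms are natural. Norms and inner products of functions on $\Omega$ are taken under $\mathbb Q$. Outside Section 5, the constants in $O(\cdot)$ and $\mathrm{poly}(\cdot)$ are absolute. The only property of the LDLR needed for Theorem 1.4 is that $\mathbb E_{\mathbb P}\,p=\langle L_{\le k},p\rangle$ whenever $\deg p\le k$.

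On $\{\pm1\}^n$ we use the standard Fourier coefficients $\hat g(S)$ and derivatives $\partial_i$, $\partial_S$ [O'D14]. We use the Poincaré inequality $\operatorname{Var}g\le\sum_i\mathbb E(\partial_ig)^2$ and the Bonami inequality $\|g\|_4^2\le\sum_S3^{|S|}\hat g(S)^2$.

### 2.2 Moves, boxes and cubes

Fix $t\in(0,1)$. A random *move* is a pair $m=(B,y)$. The set $B\subseteq[N]$ contains each coordinate independently with probability $t$, and $y\sim\mathbb Q$ is independent of $B$. Applying $m$ to $x$ overwrites $x_B$ with $y_B$.

Given moves $m_a=(B_a,y_a)$, define the *box*
$$[x;m_0,\dots,m_j]=\prod_{i=1}^N\big(\{x_i\}\cup\{y_{a,i}: i\in B_a\}\big).$$
A *cube* is a product set whose factors have one or two elements, such as $[x;m]$.

If $X\sim\mathbb Q$, then conditionally on the set $[X;m]$, the point $X$ is uniform on that set. This is because the two values in a factor are exchangeable. For a family $E$ of cubes, write
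$$\varphi_E(x)=\Pr_m\big([x;m]\in E\big).$$

## 3 General Ingredients

### 3.1 From restrictions to boxes

Fix $\kappa\in(0,1/10]$. Call a function $g$ on a cube *flat* if $\|g-\mathbb Eg\|_4\le\kappa^2|\mathbb Eg|$ under the uniform measure on that cube.

**Lemma 3.1 (Restrictions are flat).** There is an absolute constant $C_1\ge1$ such that the following holds. Let $f:\{\pm1\}^n\to\mathbb R$ have degree at most $D$, and let $t\le(\kappa/D)^{C_1}$. Leave each variable free independently with probability $t$, and fix the others uniformly at random. The restriction of $f$ is flat with probability at least $1-\kappa$.

The proof is in Appendix A.

**Corollary 3.2.** Let $f:\Omega\to\mathbb R$ have degree at most $D$. Put $t=(\kappa/2D^2)^{C_1}$ and $\Lambda=4(2DN+1)^{D^2}$. Let $X\sim\mathbb Q$ and the moves $m_0,\dots,m_D$ be independent.

(i) With probability at least $1-\kappa$, $f$ is flat on $[X;m_0]$.

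(ii) With probability at least $1-2\kappa$, we have $|f|\le\Lambda|f(X)|$ on $[X;m_0,\dots,m_D]$.

*Proof.* For $r\ge1$, draw independent values $Y_{i,z}\sim\mathbb Q_i$, indexed by $i\in[N]$ and $z\in\{\pm1\}^r$. Given these values, the function $\xi\mapsto f((Y_{i,\xi_i})_i)$ has degree at most $rD$ in $rN$ bits.

Take $\xi$ uniform, and declare each bit free with probability $t$. Put $X_i=Y_{i,\xi_i}$. Let the $a$-th move contain coordinate $i$ when the $a$-th bit of $\xi_i$ is free. Its value there is $Y_{i,z}$, where $z$ is $\xi_i$ with that bit flipped. Then $X$ and the $r$ moves are independent and have the required laws. Their box lies in the image of the free subcube through $\xi$.

For $r=1$, the uniform measure on this subcube maps to the uniform measure on $[X;m_0]$. Lemma 3.1 gives (i).

For $r=D+1$ the degree is at most $2D^2$, so the restriction $g$ is flat with probability at least $1-\kappa$. In that case, Cauchy–Schwarz on its Fourier expansion gives $\max|g|\le2(2DN+1)^{D^2}|\mathbb Eg|$. By Markov's inequality, $|g(\xi)|\ge|\mathbb Eg|/2$ except with probability at most $(2\kappa^2)^4\le\kappa$. This proves (ii). ∎

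### 3.2 From boxes to certificates

**Definition 3.3 (Scheme).** A *scheme* for $g$ is a finite rooted tree with a function $g_v:\Omega\to\mathbb R$ at each node $v$, and with $g$ at the root. The children of each internal node $v$ are partitioned into *options*, and every option $o$ satisfies
$$g_v=\sum_{w\in o}g_w\quad\text{on all of }\Omega.$$
A cube $\mathsf C$ is *$s$-certified at $v$* if both of the following hold.

- $|g_v|\le s$ on $\mathsf C$.
- Either $v$ is a leaf, or $v$ has an option $o$ such that $\mathsf C$ is $s$-certified at every $w\in o$.

When no node is named, we mean the root.

For an integer $M\ge2$, set
$$T=\lceil3t^{-1}\log N\rceil,\qquad u=\lceil3t^{-1}\log M\rceil,\qquad F=2TNq\,M^T. \tag{3}$$
A scheme has *order $j$* if it meets four conditions: its depth is at most $j$, all its functions have degree at most $j$, each node has at most $F$ children, and each leaf function depends on at most $u+j$ coordinates.

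**Lemma 3.4 (Boxes to certificates).** Let $g$ have degree at most $j$, and let $s>0$. There is a scheme of order $j$ for $g$ such that
$$\Pr\big(|g|\le s\text{ on }[X;m_0,\dots,m_j],\text{ but }[X;m_0]\text{ is not }2^js\text{-certified}\big)\le\epsilon_j,$$
where $\epsilon_j=(4TNq^2)^j/M$.

*Proof.* We use induction on $j$. If $j=0$ then $g$ is constant, and a single node suffices. Now let $j\ge1$. For $a,b\in\Omega_i$, the difference
$$\Delta_i^{a,b}g(x)=g(x^{i\to a})-g(x^{i\to b})$$
has degree at most $j-1$. For each such difference, fix the scheme given by the inductive hypothesis with $2s$ in place of $s$.

**Step 1: construct the scheme.** Draw $T$ lists, each of $M$ independent moves. The root has one option for each sequence $\nu_1,\dots,\nu_T$ that takes one move from each list. Write $\nu_\ell=(B_\ell,y_\ell)$.

Let $H_{\ell,i}:\Omega\to\Omega$ apply $\nu_1,\dots,\nu_{\ell-1}$, and then apply $\nu_\ell$ to the coordinates $1,\dots,i$ only. Telescoping gives
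$$g(x)=g(H_{T,N}x)+\sum_{\ell=1}^T\sum_{i\in B_\ell}\sum_{a\in\Omega_i}\chi_{\ell,i,a}(x)\cdot\big(\Delta_i^{a,y_{\ell,i}}g\big)(H_{\ell,i}x),$$
where $\chi_{\ell,i,a}(x)=\mathbf 1\{(H_{\ell,i-1}x)_i=a\}$ depends on at most one coordinate.

The terms on the right form the option. The first term is a leaf. Each other term is the root of a copy of the scheme for $\Delta_i^{a,y_{\ell,i}}g$, in which every function $g'$ is replaced by $\chi_{\ell,i,a}\cdot(g'\circ H_{\ell,i})$.

This scheme has order $j$ provided that every sequence leaves fewer than $u$ coordinates outside $B_1\cup\dots\cup B_T$. By a union bound, this covering condition fails with probability at most
$$M^TN^ue^{-tuT}\le e^{-tuT/3}\le\tfrac12.$$

**Step 2: a reversible walk.** Condition on $\mathbf m=(m_0,\dots,m_{j-1})$. Call a pair $(x,\nu)$ *good* if $|g|\le s$ on $[x;\mathbf m,\nu]$. Let $r(x)$ be the probability that $(x,\nu)$ is good for a random move $\nu$.

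If $(X,m_j)$ is good, start a walk at $X_0=X$. At step $\ell$, take the first move $\nu_\ell$ in list $\ell$ for which $(X_{\ell-1},\nu_\ell)$ is good, and apply it to obtain $X_\ell$. If there is no such move, the walk dies. All laws below are sub-probability laws, restricted to the event that the walk starts and survives. They include the randomness of the lists.

We claim that the law of $X_\ell$ is at most $r\,\mathbb Q$. This holds with equality for $\ell=0$. Suppose it holds for $\ell-1$. Given $X_{\ell-1}=x$, a good move $\nu$ is selected with probability at most $\Pr(\nu)/r(x)$. Therefore
$$\Pr(X_{\ell-1}=x,\ \nu_\ell=\nu)\le\mathbb Q(x)\Pr(\nu)\,\mathbf 1\{(x,\nu)\text{ good}\}. \tag{4}$$
For $\nu=(B,y)$, exchanging $x_B$ with $y_B$ preserves both $\mathbb Q(x)\Pr(\nu)$ and the box $[x;\mathbf m,\nu]$. So under the measure on the right of (4), the new point has the same law $r\,\mathbb Q$ as the old one. This proves the claim.

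There are two consequences. First, the walk dies at a given step with probability at most $\mathbb E_{\mathbb Q}[r(1-r)^M]\le1/M$. Second, by (4), each intermediate point $X_{\ell,i}=H_{\ell,i}X$ has law at most $\mathbb Q$, conditionally on $\mathbf m$.

The inductive hypothesis therefore applies to $(X_{\ell,i},\mathbf m)$. Except with probability $T/M+TNq^2\epsilon_{j-1}$, a walk that starts also survives, and for all $\ell,i,a,b$,
$$|\Delta_i^{a,b}g|\le2s\text{ on }[X_{\ell,i};\mathbf m]\ \Longrightarrow\ [X_{\ell,i};m_0]\text{ is }2^js\text{-certified for }\Delta_i^{a,b}g. \tag{5}$$

**Step 3: the walk supplies a certificate.** Suppose the walk starts, survives, and satisfies (5). Let $\mathsf C=[X;m_0]$, and take the option chosen by the walk. Note that $H_{\ell,i}(\mathsf C)\subseteq[X_{\ell,i};m_0]$. By goodness, both $g$ and the leaf $g\circ H_{T,N}$ are bounded by $s$ on $\mathsf C$.

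Consider the child indexed by $(\ell,i,a)$. If $\chi_{\ell,i,a}$ vanishes on $\mathsf C$, then so does every function in its subtree, and $\mathsf C$ is certified there.

Otherwise, $a$ belongs to the $i$-th factor of $[X_{\ell-1};m_0]$. Take any point of $[X_{\ell,i};\mathbf m]$ and set its $i$-th coordinate to $a$ or to $y_{\ell,i}$. The result lies in $[X_{\ell-1};\mathbf m,\nu_\ell]$, where $|g|\le s$. So the premise of (5) holds with $b=y_{\ell,i}$. Pulling its conclusion back along $H_{\ell,i}$ certifies $\mathsf C$ at this child.

Finally, by averaging, some choice of lists meets the covering condition and has failure probability at most $2(T/M+TNq^2\epsilon_{j-1})\le\epsilon_j$. Fix that choice. ∎

### 3.3 From certificates to polynomials

**Lemma 3.5 (Averages over cubes have nearly low degree).** There is an absolute constant $C_2$ such that the following holds. Let $E$ be a family of cubes. Let $g$ have degree at most $D$, with $|g|\le1$ on every cube of $E$. For every $k$, there is a polynomial $p$ of degree at most $k$ with
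$$\|\varphi_E\,g-p\|_8\le(4N)^D\exp\big(-k(t/2)^{C_2}\big).$$

The proof is in Appendix B. This approximation holds only on average under $\mathbb Q$. The next lemma adds a polynomial $\Xi$ that detects the points at which it cannot be trusted.

**Lemma 3.6 (Certificates to polynomials).** Fix a scheme of order $D$ for $g$, a family $E$ of $1$-certified cubes, and $\theta\in(0,1/2]$. There are polynomials $\tilde\varphi$, $\tilde\psi$ and $\Xi\ge0$, of degree $\mathrm{poly}(D,u,1/t,\log(F/\theta))$, such that
$$\|\tilde\varphi-\varphi_E\|_8\le\theta,\qquad\|\tilde\psi-\varphi_Eg\|_8\le\theta,\qquad\|\Xi\|_2\le\theta.$$
Moreover, for every $x\in\Omega$,
$$\Xi(x)\le1\ \text{ and }\ |\tilde\varphi(x)|\ge\theta\quad\Longrightarrow\quad\left|\frac{\tilde\psi(x)}{\tilde\varphi(x)}-g(x)\right|\le\theta .$$

*Proof.* **Step 1: exact identities.** We assign to each node $v$ a family $E_v$ of cubes certified at $v$. The root receives $E$. At an internal node $v$, choose for each $\mathsf C\in E_v$ one option that certifies it. This partitions $E_v$ into families $E_o$. Put $E_w=E_o$ for all $w\in o$.

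Write $\varphi_v=\varphi_{E_v}$, $\varphi_o=\varphi_{E_o}$ and $\psi_v=\varphi_vg_v$. If $\varphi_v(x)>0$, then $x$ lies in a cube of $E_v$, so $|g_v(x)|\le1$. Hence all these functions are bounded by $1$. At an internal node $v$, for each of its options $o$,
$$\varphi_v=\sum_{o'}\varphi_{o'},\qquad\psi_v\varphi_o=\varphi_v\sum_{w\in o}\psi_w . \tag{6}$$
At a leaf $v$,
$$\varphi_v\mathbf 1\{|g_v|>1\}=0,\qquad\psi_v=\varphi_v\,g_v\mathbf 1\{|g_v|\le1\}. \tag{7}$$
The multipliers of $\varphi_v$ in (7) are bounded by $1$ and have degree at most $u+D$.

**Step 2: approximate them.** Put $\theta_*=\theta(2F)^{-D}$. By Lemma 3.5, replace each $\varphi_v$ and $\psi_v$ by a polynomial $\tilde\varphi_v$ or $\tilde\psi_v$ within $\eta\le\theta$ in $L^8$. Use the same polynomial $\tilde\varphi_o$ for all $\varphi_w$ with $w\in o$. Let $\tilde\varphi,\tilde\psi$ be the polynomials at the root.

The *defect* of an identity is the difference of its two sides after this replacement. There are at most $3(2F)^D$ identities, and by Hölder's inequality each defect has $L^4$ norm at most $6F\eta$. Define
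$$\Xi=\theta_*^{-6}\sum(\text{defect})^2 .$$
Then $\|\Xi\|_2\le\theta$ for some $\eta$ with $\log(1/\eta)=O(D\log(F/\theta))$. All degrees are as claimed.

**Step 3: descend the tree.** Fix $x$ with $\Xi(x)\le1$, so that every defect at $x$ is at most $\theta_*^3$ in absolute value. We show that a node $v$ at depth $i$ satisfies, at $x$,
$$|\tilde\varphi_v|\ge\theta(2F)^{-i}\quad\Longrightarrow\quad|\tilde\psi_v/\tilde\varphi_v-g_v|\le(2F)^{D-i}\theta_* .$$
The case of the root is the lemma. We argue upward from the leaves.

At a leaf, $|\tilde\varphi_v|\ge\theta_*>\theta_*^3$. The first identity in (7) then forces $|g_v(x)|\le1$, and the second bounds the error by $\theta_*^2$.

At an internal node, the first identity in (6) yields an option $o$ with
$$|\tilde\varphi_o|\ge\big(\theta(2F)^{-i}-\theta_*^3\big)/F\ge\theta(2F)^{-i-1}.$$
Dividing the second identity by $\tilde\varphi_v\tilde\varphi_o$ gives
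$$\Big|\tilde\psi_v/\tilde\varphi_v-\sum_{w\in o}\tilde\psi_w/\tilde\varphi_w\Big|\le\theta_* .$$
Apply the inductive hypothesis to each $w\in o$, and use $g_v=\sum_{w\in o}g_w$. The total error is at most $\theta_*+F(2F)^{D-i-1}\theta_*\le(2F)^{D-i}\theta_*$. ∎

## 4 The Transfer Theorem

*Proof of Theorem 1.4.* Let $\kappa$ be a sufficiently small constant multiple of $\varepsilon^4$. Take $t$ and $\Lambda$ from Corollary 3.2.

**Step 1: bound the number of scales.** The functions of degree at most $D$ have a basis of $N_D\le(Nq+1)^D$ indicator functions. Consider the linear constraints $f\ge1$ on $\{h=1\}$ and $f\le-1$ on $\{h=0\}$. They are feasible, by shifting and scaling the polynomial that defines $h$. The feasible set contains no line, so it has a vertex. By Cramer's rule, the coefficients at a vertex are at most $N_D!$ in absolute value. We may therefore assume
$$h=\mathbf 1\{f>0\},\qquad1\le|f|\le f_{\max}:=N_D\cdot N_D!.$$

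For a shift $\vartheta\in[0,1]$, let $\Gamma$ consist of the numbers $\pm e^{\kappa(j+\vartheta)}$, $j\in\mathbb Z$, with absolute value in $[1/4,f_{\max}]$. Then $|\Gamma|=O(N_D^2/\kappa)$. For $1/2\le|z|\le f_{\max}$, let $\mathrm{rd}(z)$ be $z$ rounded toward zero to an element of $\Gamma$.

Let $\bar f_{\mathsf C}$ be the mean of $f$ on a cube $\mathsf C$. If $f$ is flat on $\mathsf C$, then $|\bar f_{\mathsf C}|\ge1/2$. For uniform $\vartheta$, the roundings of $f(x)$ and $\bar f_{\mathsf C}$ differ with probability at most $2|f(x)/\bar f_{\mathsf C}-1|/\kappa$. By flatness, this has mean at most $2\kappa$ over $x\in\mathsf C$. So we can fix $\vartheta$ such that, for $\mathsf C=[X;m_0]$,
$$\Pr\big(f\text{ is flat on }\mathsf C\text{ and }\mathrm{rd}(f(X))\ne\mathrm{rd}(\bar f_{\mathsf C})\big)\le2\kappa. \tag{8}$$

**Step 2: an approximate partition of unity.** Put $M=\lceil|\Gamma|(4TNq^2)^D/\kappa\rceil$ and $\Lambda'=2^{D+1}\Lambda$. For each $\gamma\in\Gamma$, apply Lemma 3.4 to $f$ with $j=D$ and $s=2\Lambda|\gamma|$. Let $E_\gamma$ be the family of cubes $\mathsf C$ such that

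- $f$ is flat on $\mathsf C$,
- $\mathrm{rd}(\bar f_{\mathsf C})=\gamma$, and
- $\mathsf C$ is $\Lambda'|\gamma|$-certified in the scheme for $\gamma$.

These families are disjoint, so the functions $\varphi_\gamma=\varphi_{E_\gamma}$ have sum at most $1$.

Combine Corollary 3.2, the bound (8), and a union bound over $\gamma$ in Lemma 3.4. Since $|f(X)|\le2|\mathrm{rd}(f(X))|$, we obtain
$$\Pr\big([X;m_0]\in E_{\mathrm{rd}(f(X))}\big)\ge1-6\kappa .$$

Define
$$S=\sum_\gamma\varphi_\gamma^2,\qquad R=\sum_\gamma\varphi_\gamma^2\,(f/\gamma-1)^2 .$$
We have $0\le1-S(x)\le\min\{1,\,2(1-\varphi_{\mathrm{rd}(f(x))}(x))\}$. Hence $\|1-S\|_4^4\le12\kappa$.

By Jensen's inequality, $R^2\le\sum_\gamma\varphi_\gamma(f/\gamma-1)^4$. On a cube of $E_\gamma$, the $L^4$ norm of $f/\gamma-1$ is at most $e^\kappa\kappa^2+e^\kappa-1\le2\kappa$. Since $X$ is conditionally uniform on its cube, it follows that $\|R\|_2\le4\kappa^2$.

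**Step 3: pass to polynomials.** Divide the scheme for $\gamma$ by $\Lambda'\gamma$, and apply Lemma 3.6 to $E_\gamma$ with $\theta=\kappa/(\Lambda'|\Gamma|)$. Call the resulting polynomials $\tilde\varphi_\gamma,\tilde\psi_\gamma,\Xi_\gamma$. In $L^8$, the polynomials $\tilde\varphi_\gamma$ and $\Lambda'\tilde\psi_\gamma$ are within $\kappa/|\Gamma|$ of $\varphi_\gamma$ and $\varphi_\gamma f/\gamma$, respectively. Put
$$p_0=\sum_{\gamma>0}\tilde\varphi_\gamma^2,\qquad\tilde S=\sum_\gamma\tilde\varphi_\gamma^2,\qquad\tilde R=\sum_\gamma(\Lambda'\tilde\psi_\gamma-\tilde\varphi_\gamma)^2,\qquad\Xi=\sum_\gamma\Xi_\gamma .$$
Then
$$\|1-\tilde S\|_4\le(12\kappa)^{1/4}+3\kappa,\qquad\|\tilde R\|_2\le16\kappa^2,\qquad\|\Xi\|_2\le\kappa. \tag{9}$$

The quantities $1/t$, $T$, $\log|\Gamma|$, $\log M$, $u$, $\log F$ and $\log(1/\theta)$ are all polynomial in $D\log(Nq)/\varepsilon$. So are the degrees of these polynomials.

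**Step 4: the pointwise bound.** Fix any $x\in\Omega$, and suppose first that $\Xi(x)\le1$. Let $\gamma$ have sign opposite to $f(x)$. By Lemma 3.6, at $x$ either $|\tilde\varphi_\gamma|<\theta$, or
$$\Lambda'\tilde\psi_\gamma/\tilde\varphi_\gamma\le f/\gamma+\kappa\le\tfrac12 .$$
In both cases $\tilde\varphi_\gamma^2\le\theta^2+4(\Lambda'\tilde\psi_\gamma-\tilde\varphi_\gamma)^2$. So the terms of $\tilde S$ with the wrong sign sum to at most $\kappa+4\tilde R$. These terms form $p_0$ when $h(x)=0$, and $\tilde S-p_0$ when $h(x)=1$. Thus
$$|h-p_0|\le|1-\tilde S|+\kappa+4\tilde R .$$

If instead $\Xi(x)>1$, then $|h-p_0|\le\max(1,\tilde S)\le|1-\tilde S|+\Xi$. In all cases,
$$|h-p_0|\le p_1:=\kappa^{1/4}+\kappa^{-1/4}(1-\tilde S)^2+\kappa+4\tilde R+\Xi .$$
By (9), $\|p_1\|_2=O(\kappa^{1/4})\le\varepsilon$. This proves (1).

For (2), note that
$$|\mathbb E_{\mathbb P}(h-p_0)|\le\mathbb E_{\mathbb P}\,p_1=\langle L_{\le k},p_1\rangle\le\varepsilon\|L_{\le k}\|_2 .$$
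Also $\mathbb E_{\mathbb P}\,p_0=\langle L_{\le k},p_0\rangle$, which is within $\varepsilon\|L_{\le k}\|_2$ of $\langle L_{\le k},h\rangle$. ∎

## 5 Applications

In this section, constants may depend on the model.

### 5.1 The LDLR of the block model

Bounds on this LDLR go back to [HS17, BBK+21]. We need the sharp constant, and a version with two labels fixed.

**Lemma 5.1.** Let $d\lambda^2<1$ and $k\le n^{1/7}$. Then
$$\|L_{\le k}\|_2^2\le\mathbb E_{\mathbb Q_\infty}W^2+o(1).$$
If $L'_{\le k}$ is the LDLR of $\mathbb P$ conditioned on the labels of two given vertices, then $\|L'_{\le k}-L_{\le k}\|_2=o(1)$.

*Proof.* Let $U$ be a set of zero or two vertices whose labels are fixed. Call the other vertices *free*. Use the orthonormal basis of products of standardized edge indicators, indexed by graphs $H$. If $H$ has $e$ edges, the squared coefficient of the likelihood ratio at $H$ is
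$$w(H)=(d_n/n)^{e}\Big(\mathbb E\prod_{ij\in H}A(\sigma_i,\sigma_j)\Big)^2,\qquad d_n=\frac d{1-d/n}.$$
This weight factors over components. It vanishes if some free vertex has degree one.

A $j$-cycle avoiding $U$ has weight $(d_n/n)^j\delta_j^2$. So disjoint unions of such cycles have total weight at most
$$\exp\Big(\sum_{j\ge3}\frac{d_n^j\delta_j^2}{2j}\Big)=\mathbb E_{\mathbb Q_\infty} W^2+o(1).$$

Call a nonempty graph *complex* if it has no free vertex of degree one, and no component that is a cycle avoiding $U$. We claim that complex graphs with at most $k$ edges have total weight $o(1)$.

Let such a graph have $v$ free vertices, and put $r=e-v$. Then
$$2r=\sum_{i\text{ free}}(\deg i-2)+\sum_{i\in U}\deg i .$$
So $1\le r\le k$, and at most $2r$ free vertices have degree three or more. Suppressing the free vertices of degree two leaves a multigraph with at most $2r+2$ vertices and $3r$ edges. There are at most $(2r+1)(2r+2)^{6r}$ such multigraphs. Each multigraph, together with a choice of path lengths, corresponds to at most $n^v$ graphs.

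Averaging over the interior labels of a path of length $\ell$ gives a factor of absolute value at most $\lambda^\ell/\min_a\pi_a$. The sum over lengths is bounded, because $d_n\lambda^2$ stays below a constant less than $1$. The total weight is therefore at most
$$\sum_{r=1}^k\big(O(r^6)/n\big)^r=o(1),$$
as claimed.

Every graph of nonzero weight is a disjoint union of cycles avoiding $U$ and at most one complex graph. Taking $U=\emptyset$ gives the first assertion.

Now let $|U|=2$. The coefficients of $L'_{\le k}$ and $L_{\le k}$ agree on graphs that avoid $U$. The remaining coefficients of $L'_{\le k}$ have squared sum $o(1)$, for every choice of the two labels. Those of $L_{\le k}$ are their averages over the labels, so they also have squared sum $o(1)$. ∎

### 5.2 Proof of Theorem 1.3

Take $c=1/(15C_0)$, $\varepsilon=n^{-c}$ and $k=\lfloor n^{1/7}\rfloor$. By Theorem 1.4 and Lemma 5.1,
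$$\mathbb P(h=1)=\langle L_{\le k},h\rangle+o(1), \tag{10}$$
uniformly over PTFs $h$ of degree $O(n^c)$. By the second assertion of Lemma 5.1, (10) also holds with $\mathbb P$ conditioned on any two labels, with the same right-hand side.

**Part (a).** Fix $\eta>0$. Polynomials are dense in $L^2$ of a product of Poisson laws. So there is a polynomial $w$ in finitely many of the $Z_j$ with $\|W-w\|_{L^2(\mathbb Q_\infty)}\le\eta$.

The function $w(Z)$ has bounded degree in the edges, so $\langle L_{\le k},w(Z)\rangle=\mathbb E_{\mathbb P}\,w(Z)$ for large $n$. Fact 1.2 and Lemma 5.1 give
$$\limsup_n\|L_{\le k}-w(Z)\|_2^2\le\mathbb E_{\mathbb Q_\infty}[W^2-2Ww+w^2]\le\eta^2 .$$
Hence, for each fixed $\tau\ge0$,
$$\begin{aligned}\mathbb P(h=1)&\le\tau\,\mathbb Q(h=1)+\mathbb E_{\mathbb Q}(w(Z)-\tau)_++\eta+o(1)\\&\le\tau\,\mathbb Q(h=1)+\mathbb E_{\mathbb Q_\infty}(W-\tau)_++2\eta+o(1).\end{aligned}$$
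Along any subsequence with $\mathbb Q(h=1)\to\alpha$, we conclude that $\limsup\mathbb P(h=1)\le\beta(\alpha)$. Since $\beta$ is continuous, (a) follows.

**Part (b).** A parity of PTFs is again a PTF: represent each by a polynomial with no zeros, and multiply. So $\mathbf 1\{\hat\sigma_i=\hat\sigma_j=a\}$ is a linear combination, with bounded coefficients, of $O(1)$ PTFs of degree $O(n^c)$. By (10) and its conditional version,
$$\mathbb P(\hat\sigma_i=\hat\sigma_j=a\mid\sigma_i,\sigma_j)=\mathbb P(\hat\sigma_i=\hat\sigma_j=a)+o(1),$$
uniformly over $i\ne j$.

Put $Y_i=\mathbf 1\{\hat\sigma_i=a\}(\mathbf 1\{\sigma_i=b\}-\pi_b)$. Since $\sigma_i$ and $\sigma_j$ are independent, $\mathbb EY_iY_j=o(1)$ uniformly over $i\neq j$. Hence $\mathbb E(\frac1n\sum_iY_i)^2\to0$. ∎

**Remark 5.2 (Sharpness).** The limiting likelihood ratio test based on $Z_3,\dots,Z_J$ thresholds the degree-$J$ polynomial $\sum_{j\le J}Z_j\log(1+\delta_j)$. Here $\log0$ is replaced by a large negative number, and ties are broken at random. Below the KS bound these likelihood ratios converge to $W$ in $L^2$ as $J\to\infty$, so the power approaches $\beta(\alpha)$.

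If $d\lambda^2\ge1$, then $V_J=\sum_{j\le J}\mu_j\delta_j^2\to\infty$. Under the two limiting laws, the statistic $\sum_{j\le J}\delta_jZ_j$ has means that differ by $V_J$ and variances $O(V_J)$. Letting $J$ grow slowly gives strong detection.

### 5.3 Planted constraint satisfaction

We use the planted model of [FPV18], with variables sampled with replacement. Fix an arity $a$ and a distribution $\mathcal D$ on $\{\pm1\}^a$ whose marginals on any $r-1$ coordinates are uniform. We observe $m$ constraints. Each consists of a uniform tuple $(i_1,\dots,i_a)\in[n]^a$ and a sign vector $z\in\{\pm1\}^a$.

Under $\mathbb Q$, the constraints are independent and $z$ is uniform. Under $\mathbb P$, a hidden assignment $x\in\{\pm1\}^n$ is uniform. Given $x$, the constraints are independent, with $(z_1x_{i_1},\dots,z_ax_{i_a})\sim\mathcal D$ independently of the tuple. Each constraint counts as one coordinate.

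**Corollary 5.3.** For every $\delta>0$ there is $c'>0$ such that the following holds. If $m\le n^{r/2-\delta}$, then every PTF of degree at most $n^{c'}$ satisfies $|\mathbb P(h=1)-\mathbb Q(h=1)|=o(1)$.

*Proof.* Let $\rho=\langle x,x'\rangle/n$ for independent uniform $x,x'$. Put
$$\Theta=\sum_{S\ne\emptyset}\Big(\mathbb E_{z\sim\mathcal D}\prod_{i\in S}z_i\Big)^2\rho^{|S|},$$
so that $|\Theta|\le2^a|\rho|^r$. The single-constraint likelihood ratios for $x$ and $x'$ have inner product $1+\Theta$. Using $\mathbb E|\rho|^s\le(s/n)^{s/2}$ for $s\ge1$,
$$\|L_{\le k}-1\|_2^2=\sum_{j=1}^k\binom mj\mathbb E\,\Theta^j\le\sum_{j\ge1}\big(2^am(rk/n)^{r/2}\big)^j .$$
This is $o(1)$ for $k=\lfloor n^{\delta/r}\rfloor$. Now apply (2) with $\varepsilon=n^{-c'}$ and $c'$ small. ∎

## A Restrictions Are Flat

This appendix proves Lemma 3.1. Throughout, $x$ is uniform on $\{\pm1\}^n$. We write $x^B$ for $x$ with the coordinates in $B$ flipped, and $x^j$ for $x^{\{j\}}$. For $v$ with values in a Euclidean space, put
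$$d_v(x,y)=\min\Big\{1,\frac{\|v(x)-v(y)\|^2}{\|v(x)\|^2}\Big\},$$
with the convention $0/0=0$. We control first a single random flip, then the gradient on a random set, and finally all derivatives.

### A.1 Weighted degree operators

Let $\mathcal V_k$ be the complex functions of degree at most $k$. Let $\operatorname{tr}$ denote the trace divided by $2^n$, and put $\|U\|_{\rm HS}^2=\operatorname{tr}U^*U$. For a complex function $g$ with no zeros, define
$$\mathcal N_g=\sum_{k\ge0}\big(I-\Pi_{g\mathcal V_k}\big),$$
where $\Pi$ denotes orthogonal projection. The matrix $\mathcal N_1$ has entries $n/2$ on the diagonal, $-1/2$ on the edges of the cube, and $0$ elsewhere.

**Lemma A.1.** If $\deg g\le D$, then $\|\mathcal N_g-\mathcal N_1\|_{\rm HS}^2\le4D\sqrt n$.

*Proof.* Let $F_r$ and $E_s$ be the eigenprojections of $\mathcal N_g$ and $\mathcal N_1$ for the eigenvalues $r$ and $s$. They have ranks $\binom nr$ and $\binom ns$. So the numbers $\operatorname{tr}(F_rE_s)\ge0$ define a coupling of two $\mathrm{Bin}(n,1/2)$ variables $r,s$. The quantity to be bounded is $\mathbb E(r-s)^2$.

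Since $g\mathcal V_r\subseteq\mathcal V_{r+D}$, we always have $s-r\le D$. The means of $r$ and $s$ are equal, so $\mathbb E|r-s|\le2D$.

Now center both variables, and put $\omega=r^2+rs+s^2\ge(r-s)^2/4$. Then $\mathbb E\omega\le3n/4$ and $\mathbb E(r-s)\omega=\mathbb E(r^3-s^3)=0$. Hence
$$\mathbb E|r-s|^3\le4\,\mathbb E|r-s|\omega=8\,\mathbb E(s-r)_+\omega\le6Dn .$$
Cauchy–Schwarz gives $\mathbb E(r-s)^2\le\sqrt{2D\cdot6Dn}\le4D\sqrt n$. ∎

### A.2 One random flip

**Lemma A.2.** Let $v$ be vector-valued of degree at most $D$, and let $B$ be a uniformly random subset of $[n]$ of size $\ell$. Then $\mathbb E\,d_v(x,x^B)=O\big(D(\ell/n)^{1/8}\big)$.

*Proof.* First let $f$ be real, of degree at most $D$, and without zeros. Put
$$s_j(x)=\frac{f(x)^2-f(x^j)^2}{f(x)^2+f(x^j)^2},\qquad c_j(x)=\frac{2f(x)f(x^j)}{f(x)^2+f(x^j)^2}.$$
We will show that
$$\mathbb E_{x,j}\frac{(f(x)-f(x^j))^2}{f(x)^2+f(x^j)^2}=\mathbb E_{x,j}(1-c_j)=O(Dn^{-1/8}). \tag{11}$$
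We may assume $m:=\lfloor\sqrt n/D\rfloor\ge1$, since otherwise (11) is trivial.

**Step 1: the $s_j$ are nearly orthogonal.** Fix $j$. Let $g(x)=f(x)+\mathrm if(x^j)$ and $w=g/\bar g$, so that $\operatorname{Re}w=s_j$. Multiplication by $w$ is unitary, and $\mathcal N_g=w\,\mathcal N_{\bar g}\,w^*$. Applying Lemma A.1 to $g$ and $\bar g$ gives
$$\frac14\sum_l\mathbb E|w(x)-w(x^l)|^2=\|w\,\mathcal N_1w^*-\mathcal N_1\|_{\rm HS}^2\le16D\sqrt n .$$

Let $O_l$ be the projection onto functions that are odd in $x_l$. The last display gives $\sum_l\|O_ls_j\|_2^2\le16D\sqrt n$. These projections commute and $O_js_j=s_j$, so $\langle s_j,s_l\rangle=\langle O_ls_j,O_js_l\rangle$. Thus $\sum_{j\ne l}|\langle s_j,s_l\rangle|\le16Dn^{3/2}$. For a uniformly random set $J$ of size $m$, it follows that
$$\mathbb E\Big(\sum_{j\in J}s_j\Big)^2\le m+16Dm^2/\sqrt n\le17m. \tag{12}$$

**Step 2: a trace inequality.** Fix $J$ and the variables outside it, and work on the remaining $m$-dimensional cube. Let $P_j$ project onto $\{fg:g\text{ does not depend on }x_j\}$. The matrix $2P_j-I$ has diagonal $s_j$, has entries $c_j$ on the edges in direction $j$, and is zero elsewhere. Since $\mathbb Es_j=0$,
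$$\operatorname{tr}\big((2P_j-I)\mathcal N_1\big)=-\tfrac12\mathbb Ec_j .$$

The range of $P_j$ meets $f\mathcal V_k$ in dimension at least $\sum_{i\le k}\binom{m-1}i$. Hence
$$\operatorname{tr}\big(P_j(I-\Pi_{f\mathcal V_k})\big)\le\tfrac12\Pr\big(\mathrm{Bin}(m-1,\tfrac12)>k\big).$$
Summing over $k$ gives $\operatorname{tr}(P_j\mathcal N_f)\le(m-1)/4$. As $\operatorname{tr}\mathcal N_f=m/2$, this says
$$\operatorname{tr}\big((2P_j-I)\mathcal N_f\big)\le-\tfrac12 .$$

With $U=\sum_{j\in J}(2P_j-I)$, we obtain from Lemma A.1 that
$$\tfrac12\sum_{j\in J}\mathbb E(1-c_j)\le\operatorname{tr}\big(U(\mathcal N_1-\mathcal N_f)\big)\le\|U\|_{\rm HS}\,(4D\sqrt m)^{1/2}.$$
Also $\|U\|_{\rm HS}^2\le\mathbb E(\sum_{j\in J}s_j)^2+m$. Average over $J$ and the fixed variables, using (12). This gives $\mathbb E_{x,j}(1-c_j)=O(D^{1/2}m^{-1/4})$, which implies (11). If $f$ has zeros, apply (11) to $f+\eta$ and let $\eta\to0$.

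**Step 3: vectors and sets.** Let $f$ be the inner product of $v$ with a standard Gaussian vector. For fixed $x,y$, with probability at least $1/2$ we have both
$$(f(x)-f(y))^2\ge\tfrac14\|v(x)-v(y)\|^2,\qquad f(x)^2+f(y)^2\le10\big(\|v(x)\|^2+\|v(y)\|^2\big).$$
Moreover, $d_v(x,y)\le5\|v(x)-v(y)\|^2/(\|v(x)\|^2+\|v(y)\|^2)$. So (11) proves the case $\ell=1$.

For general $\ell\ge1$, choose $\lfloor n/\ell\rfloor$ disjoint random sets of size $\ell$. The value of $v$ after flipping some of them is a polynomial of degree at most $D$, with one bit for each set. Apply the case $\ell=1$ to this polynomial. ∎

### A.3 The gradient on a random set

**Lemma A.3.** There is an absolute constant $C_3$ such that the following holds. Let $v$ be vector-valued of degree at most $D$, and let $\gamma,\delta\in(0,1)$. Let $B$ contain each coordinate independently with probability $t\le(\gamma\delta/2D)^{C_3}$. Then
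$$\Pr\Big(\sum_{i\in B}\|\partial_iv(x)\|^2>\gamma\|v(x)\|^2\Big)\le\delta .$$

*Proof.* For a list of disjoint sets $B_1,\dots,B_b$, define its *energy* as
$$G=\sum_i\|v(x^{B_i})-v(x)\|^2.$$
Let $b_0\ge4$ be a power of two, chosen below. Start with the singletons of $B$, padded with empty sets so that the length is a power of two and at least $b_0$. The initial energy is $4\sum_{i\in B}\|\partial_iv\|^2$. Repeatedly merge the sets along a uniformly random perfect matching, until $b_0$ sets remain. The lists are independent of $x$.

**Step 1: merging loses little energy.** Consider a round that starts with $b$ sets and energy $G$. Put
$$a_i=v(x^{B_i})-v(x),\qquad a_{ij}=v(x^{B_i\cup B_j})-v(x)-a_i-a_j .$$
Summing over matched pairs, let
$$Y=\sum\langle a_i,a_j\rangle,\qquad Y'=\sum\min\{\|a_{ij}\|^2,\|a_i+a_j\|^2\}.$$
For any vectors $p,r$ we have $\|p+r\|^2\ge\|p\|^2-2\|p\|\min\{\|p\|,\|r\|\}$. By Cauchy–Schwarz, the new energy is therefore at least
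$$G+2Y-2\sqrt{2GY'} .$$

To bound $Y'$, regard $v$ as a polynomial with one bit for each $B_i$, and let $V$ be its gradient in these bits. Then $\|V\|^2=G/4$. Flipping bit $j$ changes $V$ by a vector of squared norm $\frac14\sum_{i\ne j}\|a_{ij}\|^2$. Averaging over the matching,
$$\mathbb EY'\le\frac1{b-1}\sum_{i\ne j}\min\{\|a_{ij}\|^2,2\|a_i\|^2\}\le\frac{2G}{b-1}\sum_jd_V(x,x^{B_j}).$$
Averaging also over $x$, Lemma A.2 gives $\mathbb E[Y'/G]=O(Db^{-1/8})$.

To bound $Y$, generate the matching from a random split into two halves and a random bijection between them. Let $S_1,S_2$ be the sums of the $a_i$ over the two halves. Given the split, $Y$ has mean
$$\frac2b\langle S_1,S_2\rangle\ge-\frac{\|S_1-S_2\|^2}{2b},$$
and $\mathbb E\|S_1-S_2\|^2\le2G$. Hoeffding's variance formula [Hoe51] shows that $\operatorname{Var}\sum_iz_{i,\pi(i)}\le\sum_{i,j}z_{ij}^2/(m-1)$ for a uniform permutation $\pi$ of $[m]$. So the conditional variance of $Y$ is at most $G^2/b$. Hence the negative part of $Y$ has mean at most $2G/\sqrt b$.

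It follows that the expected fraction of the energy lost in this round is $O(\sqrt D\,b^{-1/16})$, where a gain counts as zero loss. These bounds form a geometric series over the rounds. So for some $b_0=\mathrm{poly}(D/\delta)$, at least half of the initial energy remains, except with probability $\delta/2$.

**Step 2: few sets carry little energy.** Suppose the event in the lemma occurs and half of the energy remains. Then the final sets satisfy $\sum_{i\le b_0}d_v(x,x^{B_i})\ge\gamma$.

A uniformly chosen final set has a permutation-invariant law and is contained in $B$. By Lemma A.2 and Jensen's inequality, the last sum has mean $O(b_0Dt^{1/8})$. For $C_3$ large, Markov's inequality bounds the probability by $\delta/2$. ∎

### A.4 Proof of Lemma 3.1

Let $R$ be the set of free variables, and generate the fixed values from $x$. Put $\Theta=400D/\kappa^4$ and
$$W_j=\sum_{S\subseteq R,\ |S|=j}(\partial_Sf(x))^2 .$$

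**Step 1: the derivatives decay at most points.** Fix $1\le j\le D$. Form $B\subseteq R$ by keeping each element independently with probability $1/j$. Let
$$v=(\partial_Sf)_{S\subseteq R\setminus B,\ |S|=j-1},$$
so that $\|v(x)\|^2\le W_{j-1}$.

The sum $\sum_{i\in B}\|\partial_iv(x)\|^2$ is the part of $W_j$ from sets that meet $B$ exactly once. Given $x$ and $R$, it lies in $[0,W_j]$ and has mean at least $W_j/e$. So it is at least $W_j/5$ with probability at least $1/5$.

Given $R\setminus B$, the set $B$ contains each remaining coordinate independently with a common probability at most $t$. Fix $x$ on $R\setminus B$, and apply Lemma A.3 with $\gamma=1/(10\Theta)$ and $\delta=\kappa/(10D)$. This is allowed when $C_1$ is large, and it gives
$$\Pr\big(W_j>W_{j-1}/(2\Theta)\big)\le5\delta .$$

Define the vector $J(x)=(\Theta^{|S|/2}\partial_Sf(x))_{S\subseteq R}$. By a union bound over $j$, with probability at least $1-\kappa/2$,
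$$\|J(x)\|^2=\sum_j\Theta^jW_j\le2f(x)^2. \tag{13}$$
So with probability at least $1-\kappa$ over the restriction, (13) holds on at least half of the free subcube. Fix such a restriction $g$.

**Step 2: from most points to $L^4$.** At every point,
$$\sum_{i\in R}\|\partial_iJ\|^2\le\frac D\Theta\|J\|^2\le\frac{\|J\|^2}{400} .$$
Let $\bar J=(\Theta^{|S|/2}\hat g(S))_S$ be the mean of $J$ on the subcube. The Poincaré inequality gives $\mathbb E\|J-\bar J\|^2\le\|\bar J\|^2/399$.

Hence $\|J-\bar J\|\le\|\bar J\|/10$ on more than half of the subcube. Some such point also satisfies (13). Comparing the coordinates indexed by $S=\emptyset$ at that point gives
$$|\mathbb Eg|\ge\Big(\frac{0.9}{\sqrt2}-0.1\Big)\|\bar J\|\ge\frac12\|\bar J\| .$$
By the Bonami inequality,
$$\|g-\mathbb Eg\|_4^2\le\sum_{S\ne\emptyset}3^{|S|}\hat g(S)^2\le\frac3\Theta\|\bar J\|^2\le\kappa^4(\mathbb Eg)^2 .$$
So $g$ is flat. ∎

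## B Averages over Cubes Have Nearly Low Degree

This appendix proves Lemma 3.5. Put $r=8/7$. Let $T_z$ be the noise operator on $(\Omega,\mathbb Q)$, which multiplies the orthogonal component of degree $j$ by $z^j$. By duality between $L^8$ and $L^r$, it suffices to prove
$$\langle\varphi_Eg,v\rangle\le(4N)^D\exp\big(-k(t/2)^{C_2}\big)\|v\|_r$$
for every real function $v$ orthogonal to all functions of degree at most $k$.

**Step 1: a noisy view of $X$.** Independently for each $i$, draw $a_i,b_i\sim\mathbb Q_i$. Let $\omega_i=(a_i,b_i)$ with probability $t$, and $\omega_i=(a_i,a_i)$ otherwise. Let $X_i$ be the first entry of $\omega_i$ with probability $3/4$, and the second entry otherwise. Let $\mathsf C$ be the cube formed by the entries of $\omega$.

Then $(X,\mathsf C)$ has the law of $(X,[X;m])$. Given $(X,\mathsf C)$, the point $a$ agrees with $X$ on each two-element factor independently with probability $3/4$.

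For $\mathsf C\in E$, identify $\mathsf C$ with a Boolean cube, and multiply each Fourier coefficient of $g|_{\mathsf C}$ at level $j$ by $2^j$. Let $\Phi(\omega)$ be the value of the resulting function at $a$. For $\mathsf C\notin E$, put $\Phi(\omega)=0$. Then
$$|\Phi|\le2^D(N+1)^{D/2}\le(4N)^D,\qquad \mathbb E[\Phi\mid X,\mathsf C]=g(X)\mathbf 1\{\mathsf C\in E\}.$$
Writing $\mathcal Kv(\omega)=\mathbb E[v(X)\mid\omega]$, we get
$$\langle\varphi_Eg,v\rangle=\mathbb E[\Phi\cdot\mathcal Kv]\le(4N)^D\|\mathcal Kv\|_r .$$

**Step 2: comparison with the noise operator.** We show that, for an absolute constant $c_0\in(0,1/2]$ and $\rho=1-c_0t$, every real $v$ satisfies $\|\mathcal Kv\|_r\le\|T_\rho v\|_r$. Equivalently, $\mathcal KT_\rho^{-1}$ is a contraction in $L^r$. Such contractions tensorize by Fubini's theorem, so we may assume $N=1$.

Write $y^*=\operatorname{sgn}(y)|y|^{r-1}$, and define
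$$G(y,z)=\frac{|y|^r+|z|^r}2-\frac12\Big|\frac{3y+z}4\Big|^r-\frac12\Big|\frac{y+3z}4\Big|^r,\qquad H(y,z)=(y^*-z^*)(y-z).$$
Both functions are continuous, homogeneous of degree $r$, and positive when $y\ne z$. Both vanish to exactly second order at $y=z\ne0$. By compactness, $G\ge c_0H$ for some $c_0\in(0,1/2]$.

For independent $a,b\sim\mathbb Q$, the definition of $\mathcal K$ gives
$$\|\mathcal Kv\|_r^r=\|v\|_r^r-t\,\mathbb EG(v(a),v(b)).$$
Convexity of $|\cdot|^r$ gives
$$\|T_\rho v\|_r^r\ge\|v\|_r^r-(1-\rho)\,r\,\mathbb E[v^*(v-\mathbb Ev)]=\|v\|_r^r-\frac{c_0tr}2\,\mathbb EH(v(a),v(b)).$$
Since $r/2\le1$, the comparison follows.

**Step 3: decay at high degree.** We use Stein's theorem [Ste70, Chapter III, Theorem 1]. It states that a symmetric Markov semigroup extends analytically to contractions of complex $L^r$ at all complex times $w$ with $|\arg w|<\frac\pi2(1-|2/r-1|)$. For $r=8/7$ this angle is $\pi/8$.

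Apply this to the semigroup $T_{e^{-w}}$. The set of $z$ for which $T_z$ is a contraction of $L^r$ contains a fixed complex neighborhood of $[0,1)$. It also contains a fixed truncated wedge about the real axis with apex $1$. So for a small absolute constant $\alpha>0$, it contains the image of the unit disc under
$$z(\zeta)=1-(1-\zeta)^\alpha.$$

Let $v$ be orthogonal to all functions of degree at most $k$. The map $\zeta\mapsto T_{z(\zeta)}v$ is holomorphic on the disc, is bounded by $\|v\|_r$ in $L^r$, and vanishes to order at least $k$ at $0$. The Schwarz lemma gives $\|T_{z(\zeta)}v\|_r\le|\zeta|^k\|v\|_r$.

At $\zeta=1-(c_0t)^{1/\alpha}$ we have $z(\zeta)=\rho$. Therefore
$$\|T_\rho v\|_r\le\exp\big(-k(c_0t)^{1/\alpha}\big)\|v\|_r .$$
Combining the three steps proves the lemma. ∎
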